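# Stability of surface groups in the Hilbert–Schmidt and operator norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that fundamental groups of closed surfaces are Hilbert–Schmidt stable. In the operator norm, we prove that non-orientable surface groups are stable, and that Kazhdan's winding number is the only obstruction to stability for orientable ones. For hyperbolic surfaces, these results follow from one dimension-free estimate, with optimal exponent $1/2$, for correcting approximate unitary solutions of the surface relation. The Hilbert–Schmidt estimate also holds inside every II$_1$ factor. We give applications to trace simplices.

## 1. Introduction

A *surface word* in $k$ letters is one of
$$w=[x_1,x_2]\cdots[x_{k-1},x_k]\quad(\text{orientable, }k\text{ even}),\qquad w=x_1^2\cdots x_k^2\quad(\text{non-orientable}),$$
where $[x,y]=xyx^{-1}y^{-1}$. The group $\Gamma_w=\langle x_1,\dots,x_k\mid w\rangle$ is the fundamental group of a closed surface of Euler characteristic $2-k$.

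A *finite factor* $(M,\tau)$ is a matrix algebra $M_n=M_n(\mathbb C)$ or a II$_1$ factor, with its normalized trace. We write $\|a\|$ for the operator norm and $\|a\|_q=\tau(|a|^q)^{1/q}$. On $M_n$, the norm $\|\cdot\|_2$ is the normalized Hilbert–Schmidt (HS) norm.

A finitely presented group is *stable* in a given norm if for every $\varepsilon>0$ there is $\delta>0$, independent of $n$, such that every tuple in $U(n)$ satisfying the relations up to $\delta$ is within $\varepsilon$ of a tuple in $U(n)$ satisfying them exactly.

Ioana, Spaas and Vigdorovich [ISV] showed that the trace simplex of a free product is usually the Poulsen simplex, the unique nontrivial metrizable simplex with dense extreme points. Their method uses the freedom to perturb the free factors of a representation independently. Gao, Ioana and Vigdorovich [GIV] obtained the same conclusion for orientable surface groups, using special perturbations that preserve the relation and enlarge the ambient algebra.

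This raises a basic question: can an *arbitrary* small violation of the surface relation be repaired, *inside the given algebra*? For matrices, this is the stability problem for surface groups.

### Previously known results

* The torus and Klein bottle groups are HS-stable, being virtually abelian [HS]. The Klein bottle group is also operator norm stable (see [ESS]).
* Orientable surface groups of positive genus are not operator norm stable, by Kazhdan [Kaz] and Voiculescu [Vo]. The obstruction is a winding number [Kaz, EL].
* For the torus this is the only obstruction, by Gong–Lin [GL] and Eilers–Loring–Pedersen [ELP]; see [DHK] for a quantitative version. Lubotzky and Salomon [LS] deduced that $\mathbb Z^2$ is *flexibly* stable: correction is possible after adding $o(n)$ dimensions.
* In higher genus, Willett [Wi] showed that when the obstruction vanishes, operator norm correction is possible after adding an auxiliary representation. Fournier-Facio and Willett [FW] obtain *very flexible* stability in both norms: approximate representations are close to corners of representations of uncontrolled dimension.
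* Surface groups are flexibly stable in permutations [LLM].

To my knowledge, neither stability nor flexible stability was known, in either norm, for any closed hyperbolic surface group.

### New results

**Theorem A.** There is an absolute constant $C$ with the following property. Let $w$ be a surface word in $k\ge3$ letters, $M$ a finite factor, $x\in U(M)^k$ and $W\in U(M)$. Suppose that $w(x)=e^{ih}W$, where $h=h^*\in M$, and that $\tau(h)=0$ if $w$ is orientable.

1. There is $y\in U(M)^k$ with $w(y)=W$ and $\max_a\|y_a-x_a\|_2\le C\|h\|_2^{1/2}$.
2. If $M=M_n$, there is $y\in U(n)^k$ with $w(y)=W$ and $\max_a\|y_a-x_a\|\le C\|h\|^{1/2}$.

In the next three statements $k\ge3$, and $C$ again denotes an absolute constant.

**Theorem B.** Let $M$ be a finite factor, $x\in U(M)^k$ and $W\in U(M)$. If $w$ is orientable and $M=M_n$, assume $\det W=1$. Then there is $y\in U(M)^k$ with $w(y)=W$ and
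$$\max_a\|y_a-x_a\|_2\le C\|w(x)-W\|_2^{1/4}.$$
For non-orientable $w$ the exponent can be taken to be $1/2$. In particular, **the fundamental group of every closed surface is Hilbert–Schmidt stable.**

For orientable $w$ and $x\in U(n)^k$ with $\|w(x)-1\|<2$, the *winding number* is the integer $\nu(x)=\frac1{2\pi i}\operatorname{Tr}\log w(x)$. It is locally constant and vanishes on representations.

**Theorem C.** Let $x\in U(n)^k$ and $\delta=\|w(x)-1\|\le1$. If $w$ is non-orientable, or if $w$ is orientable and $\nu(x)=0$, then $x$ is within $C\sqrt\delta$ in operator norm of a representation $\Gamma_w\to U(n)$.

In every case, $x$ is within $C\delta^{1/4}$ of a corner of a representation of dimension at most $(1+\sqrt\delta)n$.

Thus, in the operator norm, **non-orientable surface groups are stable, the winding number is the only obstruction for orientable ones, and all are flexibly stable.**

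A trace on a group is *hyperlinear* if it comes from a unitary representation in a tracial ultraproduct of matrix algebras. For a countable group $\Lambda$ and $\lambda\in\Lambda$, put
$$\Gamma_w(\Lambda,\lambda)=\langle\Lambda,x_1,\dots,x_k\mid w=\lambda\rangle .$$
If $\lambda$ has infinite order, this is an amalgam $\Lambda*_{\mathbb Z}\mathbb F_k$.

**Corollary D.**

1. Every hyperlinear trace on $\Gamma_w$ is a pointwise limit of normalized characters of finite-dimensional representations. For orientable $w$ these can be taken irreducible, and the hyperlinear traces form a closed face which is the Poulsen simplex.
2. Let $k\ge5$ and $\Gamma=\Gamma_w(\Lambda,\lambda)$, with $\Lambda$ and $\lambda$ arbitrary. For every separable II$_1$ factor $M$, the homomorphisms $\pi:\Gamma\to U(M)$ with $\pi(\Gamma)'\cap M=\mathbb C$ are dense for pointwise $\|\cdot\|_2$-convergence. In particular, the trace simplex of $\Gamma$ is the Poulsen simplex.
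3. If $\Lambda$ is finitely presented and HS-stable, so is $\Gamma_w(\Lambda,\lambda)$, provided that $w$ is non-orientable or $\lambda\in[\Lambda,\Lambda]$.

Part 2 supplies a large class of amalgams with Poulsen trace simplex, as asked for in [GIV].

### Method

We minimize the defect plus a small penalty for moving, and show that a minimizer must halve the defect. If it does not, the gradient $H$ of the defect nearly commutes, or nearly anticommutes, with certain words in the unitaries. From $H$ we build a trace on a limiting von Neumann algebra.

For this trace, the directions that preserve the relation to first order have dimension at least $k-1$. An index computation shows that the second variation can be semidefinite on at most $k/2$ of these dimensions. This is a contradiction precisely when the Euler characteristic is negative.

The count is inspired by the Atiyah–Bott formula for the Morse index of Yang–Mills connections [AB], and the quadratic form involved is a version of the cup product form in [Go]. The proof uses neither result. It does not give an explicit value of $C$.

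## 2. The variation of a surface word

It suffices to prove Theorem A for the two words
$$[x_1,x_2][x_3,x_4]\quad(k=4,\ \chi=1),\qquad x_1^2x_2^2x_3^2\quad(k=3,\ \chi=-1).$$
Indeed, every surface word with $k\ge3$ begins with one of these. The other variables can be frozen and absorbed into $W$.

Through Section 6, $w$ is one of these two words, $\chi$ is the indicated sign, and $m=2k$ is the length of $w$. We call $h\in M$ *balanced* if it is self-adjoint and, when $\chi=1$, has trace zero.

Let $j(a)$ be the first position at which $x_a$ occurs in $w$. Let $j\mapsto j'$ exchange the two positions of each letter. The pairs are
$$\{1,3\},\{2,4\},\{5,7\},\{6,8\}\quad(\chi=1),\qquad\{1,2\},\{3,4\},\{5,6\}\quad(\chi=-1).$$

Fix $y\in U(M)^k$, and let $p_j$ be the product of the first $j$ letters of $w(y)$. Given self-adjoint $\xi_1,\dots,\xi_k\in M$, put $y_a(t)=e^{it\xi_a}y_a$. Then
$$w(y(t))=e^{itv_1}\cdots e^{itv_m}\,w(y),$$
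where $v_j=p_{j-1}\xi_ap_{j-1}^*$ if the $j$th letter is $x_a$, and $v_j=-p_j\xi_ap_j^*$ if it is $x_a^{-1}$.

So $v_{j(a)}$ is a fixed unitary conjugate of $\xi_a$, and there are unitaries $u_a$, depending only on $y$, such that
$$v_{j(a)'}=-\chi\,u_av_{j(a)}u_a^*.\tag{1}$$
Call a self-adjoint tuple $v\in M^m$ *admissible* if it satisfies (1). Every admissible tuple arises from a unique $\xi$. Put
$$\Sigma v=\sum_jv_j,\qquad Q(v)=\frac i2\sum_{j<l}(v_jv_l-v_lv_j).$$
By the Baker–Campbell–Hausdorff formula, for small $t$,
$$w(y(t))=e^{i\eta(t)}w(y),\qquad\eta(t)=t\,\Sigma v+t^2Q(v)+O(t^3).\tag{2}$$
The higher terms are commutators, so $\tau(\eta(t))=t\,\tau(\Sigma v)$. By (1), $\eta(t)$ is balanced.

If only $\xi_a$ is nonzero, then for every $H\in M$,
$$\tau(H\,\Sigma v)=\tau\big((H-\chi u_a^*Hu_a)\,v_{j(a)}\big).\tag{3}$$

## 3. An index bound

Let $N$ be a von Neumann algebra with a faithful normal tracial state. We give $M_d(N)$ the induced trace $\operatorname{Tr}$ with $\operatorname{Tr}1=d$, and identify $b\in N$ with $\operatorname{diag}(b,\dots,b)$.

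Regard $\Sigma$ as the row $(1,\dots,1)$ of length $m$. Define the Hermitian scalar matrix $B$ by
$$B_{jl}=i\operatorname{sgn}(l-j).$$
Given unitaries $U_1,\dots,U_k\in N$, let $\iota\in M_m(N)$ have entry $U_a$ at $(j(a)',j(a))$, entry $U_a^*$ at $(j(a),j(a)')$, and zeros elsewhere. It is a self-adjoint unitary. The projection
$$P=\tfrac12(1-\iota)\tag{4}$$
has trace $k$, and its range is given by the equations $v_{j(a)'}=-U_av_{j(a)}$.

**Lemma 1.** Let $J\in N$ be a self-adjoint unitary with $U_aJ=\chi JU_a$ for all $a$. If $E\le P$ is a projection with $\Sigma E=0$ and $EBJE\le0$, then $\operatorname{Tr}E\le k/2$.

*Proof.* Let $J_\pm=(1\pm J)/2$, let $S=\sum_{j<m}e_{j+1,j}$ be the shift matrix, and put $\sigma=SJ_++S^*J_-$. Then $\|\sigma\|\le1$.

*Step 1: two nilpotent operators.* Write $j^\pm$ for the range of $e_{jj}J_\pm$. The operator $\sigma$ maps $j^+$ into $(j+1)^+$ and $j^-$ into $(j-1)^-$, where out-of-range indices mean zero. The operator $\iota$ replaces $j$ by $j'$ and multiplies the sign by $\chi$.

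Hence $\iota\sigma$ moves these subspaces along the following chains and kills the last member of each. For $\chi=1$ the chains are
$$3^+,2^+,1^+,4^+,7^+,6^+,5^+,8^+\qquad\text{and}\qquad6^-,7^-,8^-,5^-,2^-,3^-,4^-,1^-.$$
For $\chi=-1$ they are
$$2^-,2^+,4^-,4^+,6^-,6^+\qquad\text{and}\qquad5^+,5^-,3^+,3^-,1^+,1^-.$$
So $\sigma$ and $\iota\sigma$ are nilpotent, and all their positive powers have trace zero.

*Step 2: a determinant.* For $0\le t\le1$ put $T_t=(1+t\sigma)(1-t\sigma)^{-1}$ and $K_t=PT_tP$. Then
$$\operatorname{Re}T_t=(1-t\sigma^*)^{-1}(1-t^2\sigma^*\sigma)(1-t\sigma)^{-1}\ge0.$$
Expanding $T_1=1+2\sum_{l\ge1}\sigma^l$ gives $T_1=\Sigma^*\Sigma+iBJ$.

Since $1-t\iota\sigma=P(1+t\sigma)+(1-P)(1-t\sigma)$, we have
$$(1-t\iota\sigma)(1-t\sigma)^{-1}=PT_t+(1-P)=\begin{pmatrix}K_t&*\\0&1\end{pmatrix}$$
relative to $P$ and $1-P$. The left side is invertible, so $K_t$ is invertible in the corner $PM_m(N)P$. From now on we work in this corner.

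The spectrum of $K_t$ lies in $\{\operatorname{Re}z\ge0\}\setminus\{0\}$, so its principal logarithm is defined. Taking traces of logarithmic derivatives in the last display and using Step 1,
$$\frac d{dt}\operatorname{Tr}\log K_t=\operatorname{Tr}\big((1-t\sigma)^{-1}\sigma\big)-\operatorname{Tr}\big((1-t\iota\sigma)^{-1}\iota\sigma\big)=0.$$
As $K_0=P$, we obtain $\operatorname{Tr}\log K_1=0$.

*Step 3: the argument of the determinant.* If $a$ is positive and invertible, $b$ is self-adjoint, and $c=a^{-1/2}ba^{-1/2}$, then
$$\operatorname{Im}\operatorname{Tr}\log(a+ib)=\operatorname{Tr}\arctan c.$$
Indeed, $\operatorname{Tr}\log(a+itb)$ and $\operatorname{Tr}\log(1+itc)$ have the same derivative in $t$, and both are real at $t=0$.

For $s>0$ take $a=P\Sigma^*\Sigma P+s^2P$ and $b=PBJP-sP$. Then
$$E(b+a/s)E=EBJE\le0.$$
So the quadratic form of $c+1/s$ is nonpositive on the range of $a^{1/2}E$. The projection onto this range has trace $\operatorname{Tr}E$, and its meet with $1_{(-1/s,\infty)}(c)$ is zero. Hence $\operatorname{Tr}1_{(-\infty,-1/s]}(c)\ge\operatorname{Tr}E$, and
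$$\operatorname{Im}\operatorname{Tr}\log\big(K_1+(s^2-is)P\big)\le-\arctan(1/s)\operatorname{Tr}E+\frac\pi2(k-\operatorname{Tr}E).$$
Letting $s\to0$ gives $0\le\frac\pi2(k-2\operatorname{Tr}E)$. ∎

## 4. There are no approximate local minima

We treat two settings together. In each, $\Omega_0,\dots,\Omega_k$ are positive operators on the real Hilbert space $L^2(M)_{sa}$ of self-adjoint vectors.

* **Case $q=2$:** $M$ is any finite factor, and every $\Omega_a$ is the identity.
* **Case $q=1$:** $M=M_n$, and every $\Omega_a$ has normalized trace at most $1$.

**Proposition 2.** For every $R\ge1$ there is $\kappa>0$ such that, in either setting, there are no unitaries $u_1,\dots,u_k\in M$, self-adjoint $H\in M$ and $r\in(0,R]$ satisfying all of the following:

(a) $\|H\|_q\le1$ and $\|H-\tau(H)\|_q\ge1/4$.

(b) $\|u_aHu_a^*-\chi H\|_q\le\kappa\sqrt r$ for all $a$.

(c) For every admissible $v$,
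$$\tau(HQ(v))+\frac Rr\langle\Omega_0\Sigma v,\Sigma v\rangle+\kappa\sum_{a=1}^k\langle\Omega_av_{j(a)},v_{j(a)}\rangle\ge0 .$$

*Proof.* Otherwise there is a sequence of such data with $q$ fixed and $\kappa\to0$. We suppress the index of the sequence.

*Step 1: an operator inequality.* Let $N=M\bar\otimes M^{op}$, with trace again denoted by $\tau$. The algebraic tensor product acts on $L^2(M)$ by left and right multiplication. Put
$$U_a=\chi\,u_a\otimes(u_a^*)^{op},\qquad L=H\otimes1-1\otimes H^{op},$$
and define $P$ by (4). The slice map $\mathrm{id}\otimes\tau$ is $\|\cdot\|_q$-contractive, so (a) and (b) give
$$\tfrac14\le\|L\|_q\le2,\qquad\|LU_a-\chi U_aL\|_q\le2\kappa\sqrt r.\tag{5}$$
Taking adjoints gives the same estimate for $U_a^*$.

For self-adjoint $v_j,v_l$ we have $\langle Lv_j,v_l\rangle=\tau(H(v_jv_l-v_lv_j))$. Hence
$$\langle BLv,v\rangle=-4\,\tau(HQ(v)).$$
The operators $P$, $\Sigma$, $BL=(-iB)(iL)$ and the complexified $\Omega_a$ all preserve self-adjoint vectors. Admissible tuples are dense among the self-adjoint vectors in the range of $P$. So (c) complexifies to
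$$PBLP\le P\Big(\frac{4R}r\,\Sigma^*\Omega_0\Sigma+4\kappa\sum_{a=1}^ke_{j(a),j(a)}\Omega_a\Big)P\tag{6}$$
as operators on $L^2(M)^m$.

Inequality (6) also holds in $M_m(N)$. For $M=M_n$ this is because $N=B(L^2(M))$. For a II$_1$ factor, all entries lie in the algebraic tensor product, which acts faithfully on $L^2(M)$ because $M$ is a factor. The resulting C\*-norm dominates the minimal one by Takesaki's theorem [BO, §3.4]. So positivity passes to $M_m(M\otimes_{\min}M^{op})\subset M_m(N)$.

*Step 2: a limiting trace.* Let $\mathcal A$ be the unital C\*-algebra of bounded sequences $b$, with terms in the algebras $N$, such that $\|b|L|-|L|b\|_q\to0$. For $b\in\mathcal A$, Hölder's inequality gives $\|b|L|^q-|L|^qb\|_1\to0$. So, for a free ultrafilter $\omega$,
$$\psi(b)=\lim_\omega\frac{\tau(|L|^qb)}{\tau(|L|^q)}$$
is a tracial state on $\mathcal A$. Let $(\mathcal N,\psi)$ be its GNS von Neumann algebra.

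To find elements of $\mathcal A$, we use
$$\big\||a|-|b|\big\|_q^2\le2\|a+b\|_q\|a-b\|_q .$$
For $q=1$ this is Kosaki's inequality [Ko]. For $q=2$ it follows from the Powers–Størmer inequality $\||a|-|b|\|_2^2\le\|a^*a-b^*b\|_1$. For unitaries $V,V'$ we have $|LV|=V^*|L|V$ and $|V'L|=|L|$. This gives:

> (∗) If $V,V'$ are sequences of unitaries in $M_d(N)$, with $d$ fixed and $\|LV-V'L\|_q\to0$, then the entries of $V$ belong to $\mathcal A$.

In particular $U_a\in\mathcal A$, by (5).

Let $J=1_{[0,\infty)}(L)-1_{(-\infty,0)}(L)$. Then $J\in\mathcal A$ and $L=J|L|$. For $b=U_aJ-\chi JU_a$ we have
$$b|L|=(U_aL-\chi LU_a)-\chi J\big(U_a|L|-|L|U_a\big),$$
which tends to zero in $\|\cdot\|_q$. By Hölder's inequality, $\psi(b^*b)=0$. Thus
$$U_aJ=\chi JU_a\quad\text{in }\mathcal N.\tag{7}$$

*Step 3: an approximate kernel.* Put $\rho=\sqrt{\kappa r}$, which tends to zero. Define
$$D=\Sigma P,\qquad Y=D(\rho^2+D^*D)^{-1/2},\qquad F=P-Y^*Y=\rho^2(\rho^2+D^*D)^{-1}P.$$
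Here $Y$ is a row of norm at most one. Also
$$0\le F\le P,\qquad\|\Sigma F\|=\|DF\|\le\rho.\tag{8}$$

We claim that the entries of $Y$, and hence those of $F$, belong to $\mathcal A$. Let
$$\mathcal D=\rho^{-1}\begin{pmatrix}0&D^*\\D&0\end{pmatrix}\in M_{m+1}(N),$$
and let $\mathcal D'$ be the same matrix with each $U_a$ replaced by $\chi U_a$. By (5),
$$\|L\mathcal D-\mathcal D'L\|_q=O(\kappa\sqrt r/\rho)=O(\sqrt\kappa).$$
For self-adjoint $A,A'$, Duhamel's formula gives
$$\|Le^{isA}-e^{isA'}L\|_q\le|s|\,\|LA-A'L\|_q.$$
Since $\arctan t=\int_0^\infty e^{-s}s^{-1}\sin(st)\,ds$, it follows that
$$\|L\arctan\mathcal D-(\arctan\mathcal D')L\|_q\to0.$$
By a second use of Duhamel's formula, (∗) applies to
$$V=e^{i\arctan\mathcal D}=(1+i\mathcal D)(1+\mathcal D^2)^{-1/2}.$$
The lower left block of $V$ is $iY$, which proves the claim.

Passing to $M_m(\mathcal N)$, we get
$$\Sigma F=0,\qquad\operatorname{Tr}F=k-\psi(YY^*)\ge k-1.\tag{9}$$

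*Step 4: the contradiction.* Fix a column $Z\in\mathcal A^m$ and put $X=FZ|L|^{(q-1)/2}$. Then $PX=X$. Apply $\tau(X^*\,\cdot\,X)$ to (6).

In both settings, for $b\in N$ and $0\le a\le k$,
$$\tau\big(|L|^{q-1}b^*\Omega_ab\big)\le2\|b\|^2.$$
For $q=1$ this uses $\tau(\Omega_a)\le1$. For $q=2$ it uses $\Omega_a=1$ and $\|L\|_1\le2$. By (8), the right side of (6) therefore contributes $O(\rho^2/r+\kappa)=O(\kappa)$.

Since the entries of $FZ$ lie in $\mathcal A$, the left side contributes
$$\tau\big(|L|^{q-1}Z^*FBJ|L|FZ\big)=\tau\big(|L|^qZ^*FBJFZ\big)+o(1).$$
Using the lower bound in (5), we conclude that $\psi(Z^*FBJFZ)\le0$. As $\mathcal A^m$ is dense in $L^2(\mathcal N)^m$, this means that $FBJF\le0$ in $M_m(\mathcal N)$.

Let $E$ be the support projection of $F$ in $M_m(\mathcal N)$. Then $F\le E\le P$, $\Sigma E=0$ and $EBJE\le0$. By (7), (9) and Lemma 1,
$$k-1\le\operatorname{Tr}E\le k/2.$$
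This is impossible for $k\ge3$. ∎

## 5. Proof of Theorem A(1)

Let $\arg$ take values in $(-\pi,\pi]$. Put $I=\mathbb R$ if $\chi=1$, and $I=\{0\}$ if $\chi=-1$. Let $\mathcal U=SU(n)$ if $\chi=1$ and $M=M_n$, and let $\mathcal U=U(M)$ otherwise. For $u\in\mathcal U$ define $\ell(u)\ge0$ by
$$\ell(u)^2=\sup_{\theta\in I}\big(\|\arg(e^{-i\theta}u)\|_2^2-\theta^2\big).$$
Clearly $\ell\le\pi$, and $\ell$ is lower semicontinuous for $\|\cdot\|_2$. The next lemma identifies $\ell(u)$ as the least norm of a balanced logarithm of $u$.

**Lemma 3.**

1. If $\eta$ and $h$ are balanced, then $\ell(e^{i\eta}e^{ih})\le\|\eta+h\|_2$.
2. Every $u\in\mathcal U$ equals $e^{ih}$ for a balanced $h$ with $\|h\|_2=\ell(u)$.
3. $\ell(u)^2\le\pi^2\|u-1\|_2$. If $\chi=-1$, then $\ell(u)\le\frac\pi2\|u-1\|_2$.

*Proof.* (1) Fix $\theta\in I$ and let $u_s=e^{is\eta}e^{is(h-\theta)}$. Then $\dot u_s=ia_su_s$, where $a_s$ is a unitary conjugate of $\eta+h-\theta$. Let $\varphi$ be a real trigonometric polynomial on the unit circle whose angular derivative satisfies $|\varphi'|\le1$. Then
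$$\frac d{ds}\tau\big(\varphi(u_s)^2\big)=2\tau\big(\varphi(u_s)\varphi'(u_s)a_s\big)\le2\|\varphi(u_s)\|_2\|a_s\|_2.$$
So $\|\varphi(u_1)\|_2\le|\varphi(1)|+\|\eta+h-\theta\|_2$. Letting $\varphi$ run through the Fejér means of $|\arg|$ gives
$$\|\arg u_1\|_2^2\le\|\eta+h-\theta\|_2^2=\|\eta+h\|_2^2+\theta^2.$$

(2) Let $h_0=\arg u$. If $\chi=-1$, take $h=h_0$.

Let $\chi=1$ and assume $\tau(h_0)\ge0$, the other case being symmetric. There are $t\in[-\pi,\pi]$ and a projection $p$ with
$$\tau(p)=\tau(h_0)/2\pi,\qquad1_{(t,\infty)}(h_0)\le p\le1_{[t,\infty)}(h_0).$$
For matrices this uses $\det u=1$. Then $h=h_0-2\pi p$ is balanced, satisfies $e^{ih}=u$, and has spectrum in $[t-2\pi,t]$. For $\theta=t-\pi$ we have $|\arg(e^{-i\theta}u)|=|h-\theta|$, so $\ell(u)\ge\|h\|_2$. Part 1 gives the reverse inequality.

(3) The function $g(\theta)=\|\arg(e^{-i\theta}u)\|_2$ satisfies $g(\theta)\le\min(\pi,g(0)+|\theta|)$. So $g(\theta)^2-\theta^2\le2\pi g(0)$. Finally, $g(0)\le\frac\pi2\|u-1\|_2$. ∎

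Fix $W\in\mathcal U$. Give $U(M)^k$ the complete metric $d(y,z)^2=\sum_a\|y_a-z_a\|_2^2$, and put $\mathcal E(y)=\ell(w(y)W^*)^2$.

**Lemma 4.** There is an absolute constant $c>0$ such that, whenever $\mathcal E(x)=r^2$ with $r>0$, there is $y$ with $\mathcal E(y)\le(r/2)^2$ and $d(x,y)^2\le2r/c$.

*Proof.* Apply the Borwein–Preiss variational principle [BZ, Theorem 2.5.2] to the nonnegative lower semicontinuous function $\mathcal E$, with gauge $d^2$ and weights $2^{-j-1}cr$. It gives $y,z_0,z_1,\ldots\in U(M)^k$ with
$$\mathcal E(y)\le r^2,\qquad d(y,x)^2\le2r/c,\qquad d(y,z_j)^2\le2r/c,$$
such that $y$ minimizes $\mathcal E+\Pi$, where
$$\Pi=cr\sum_{j\ge0}2^{-j-1}d(\,\cdot\,,z_j)^2.$$
(For matrices, one can take all $z_j=x$ and use compactness.)

Suppose that $\mathcal E(y)>(r/2)^2$. Write $w(y)W^*=e^{ih}$ as in Lemma 3(2), and put $H=h/r$. Then $\frac12\le\|H\|_2\le1$.

Vary $y$ as in Section 2, and write $\|\xi\|_2^2=\sum_a\|\xi_a\|_2^2$. For a unitary $z$ we have
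$$\|e^{it\xi_a}y_a-z\|_2^2=2-2\operatorname{Re}\tau(e^{it\xi_a}y_az^*).$$
In this expression the coefficient of $t$ has absolute value at most $2\|\xi_a\|_2\|y_a-z\|_2$, and the coefficient of $t^2$ is at most $\|\xi_a\|_2^2$. Hence $\Pi(y(t))=\Pi(y)+t\Pi_1+t^2\Pi_2+O(t^3)$, with
$$|\Pi_1|\le\sqrt{8c}\,r^{3/2}\|\xi\|_2,\qquad\Pi_2\le cr\|\xi\|_2^2.$$

By (2) and Lemma 3(1), $\mathcal E(y(t))\le\|h+\eta(t)\|_2^2$, with equality at $t=0$. So the smooth function $\|h+\eta(t)\|_2^2+\Pi(y(t))$ has a local minimum at $t=0$. Its first derivative vanishes, and (3) gives
$$\|u_aHu_a^*-\chi H\|_2\le\sqrt{2c}\,\sqrt r.\tag{10}$$
Its second derivative is nonnegative, which gives
$$\tau(HQ(v))+\frac1{2r}\|\Sigma v\|_2^2+\frac c2\sum_a\|v_{j(a)}\|_2^2\ge0$$
for every admissible $v$.

If $\chi=1$, then $\tau(H)=0$. If $\chi=-1$, then (10) and $r\le\pi$ give $|\tau(H)|\le\frac14$ for small $c$. In both cases $\|H-\tau(H)\|_2\ge\frac14$. For a sufficiently small absolute $c$, this contradicts Proposition 2 with $q=2$ and $R=\pi$. ∎

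In the setting of Theorem A, we have $W\in\mathcal U$ and $\mathcal E(x)\le\|h\|_2^2$. Iterating Lemma 4 gives tuples $x^{(j)}$, with $x^{(0)}=x$, such that
$$\|w(x^{(j)})-W\|_2\le\mathcal E(x^{(j)})^{1/2}\le2^{-j}\|h\|_2,\qquad d(x^{(j)},x^{(j+1)})^2\le2^{1-j}\|h\|_2/c.$$
They converge to a solution $y$ of $w(y)=W$ with $d(x,y)\le C\|h\|_2^{1/2}$. This proves Theorem A(1). ∎

## 6. Proof of Theorem A(2)

Let $\mathcal H$ be the space of Hermitian $n\times n$ matrices, with inner product $\tau(ab)$. Let $\operatorname{tr}$ denote the normalized trace of operators on $\mathcal H$.

Let $G$ be the centered Gaussian vector in $\mathcal H$ with covariance $n^{-2}\,\mathrm{Id}$. This is a GUE matrix normalized by $\mathbb E\,\tau(G^2)=1$. It is classical that $\mathbb E\|G\|\le\beta$ for an absolute constant $\beta\ge1$. We smooth the operator norm by setting
$$f_s(a)=\mathbb E\|a+sG\|\qquad(s>0).$$

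**Lemma 5.** The function $f_s$ is smooth, convex and invariant under unitary conjugation, and $\|a\|\le f_s(a)\le\|a\|+\beta s$. In its Taylor expansion
$$f_s(a+b)=f_s(a)+\tau(Hb)+\langle\Omega b,b\rangle+O(\|b\|^3),$$
we have
$$\|H\|_1\le1,\qquad\tau(Ha)\ge\|a\|-\beta s,\qquad\Omega\ge0,\qquad\operatorname{tr}\Omega\le\frac\beta{2s}.$$

*Proof.* The first assertions follow from the definition, the conjugation invariance of $G$, and Jensen's inequality. Since $f_s$ is $1$-Lipschitz for the operator norm, $\|H\|_1\le1$. Convexity gives $\Omega\ge0$ and $\tau(Ha)\ge f_s(a)-f_s(0)\ge\|a\|-\beta s$.

Finally,
$$f_{\sqrt{s^2+\varepsilon}}(a)=\mathbb Ef_s(a+\sqrt\varepsilon\,G)=f_s(a)+\varepsilon\operatorname{tr}\Omega+o(\varepsilon).$$
So $2s\operatorname{tr}\Omega=\partial_sf_s(a)\le\mathbb E\|G\|\le\beta$. ∎

**Lemma 6.** For $\eta,h\in\mathcal H$ there is $h'\in\mathcal H$ such that $e^{ih'}=e^{i\eta}e^{ih}$, $\tau(h')=\tau(\eta+h)$, and $f_s(h')\le f_s(\eta+h)$ for all $s>0$.

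*Proof.* Let $\mathcal C$ be the convex hull of the unitary conjugates of $\eta+h$. It is compact and conjugation invariant. It suffices to find $h'\in\mathcal C$ with $e^{ih'}=e^{i\eta}e^{ih}$.

The analytic path $u_t=e^{it\eta}e^{ith}$ satisfies $\dot u_t=ia_tu_t$, with $a_t$ conjugate to $\eta+h$. By Rellich's theorem [Kat, Chapter II], $u_t$ has an analytic orthonormal eigenbasis $e_j(t)$, with eigenvalues $e^{i\theta_j(t)}$ and $\theta_j(0)=0$. We have $\theta_j'(t)=\langle a_te_j(t),e_j(t)\rangle$.

Thus $\operatorname{diag}(\theta_j'(t))$ is the diagonal part of a conjugate of $\eta+h$. It lies in $\mathcal C$, because taking the diagonal part is an average of conjugations. Integrating gives $\operatorname{diag}(\theta_j(1))\in\mathcal C$, and a conjugate of this matrix is the required $h'$. ∎

**Lemma 7.** There is an absolute constant $c>0$ with the following property. If $w(x)=e^{ih_0}W$, with $h_0$ balanced and $r=\|h_0\|\in(0,1]$, then there are $y\in U(n)^k$ and a balanced $h$ with
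$$w(y)=e^{ih}W,\qquad\|h\|\le r/2,\qquad\max_a\|y_a-x_a\|\le2\sqrt r/c.$$

*Proof.* Take $c\le1/(8\beta)$ and $s=r/(8\beta)$. Consider the closed set of all $(b_1,\dots,b_k,h)\in\mathcal H^{k+1}$ such that $h$ is balanced and
$$w(e^{ib_1}x_1,\dots,e^{ib_k}x_k)=e^{ih}W.$$
On this set, minimize the coercive function
$$\Phi=f_s(h)+c\sqrt r\sum_af_{\sqrt r}(b_a).$$
Its value at $(0,\dots,0,h_0)$ is at most $r+r/8+ck\beta r\le2r$. So a minimizer $(b,h)$ has $\sum_a\|b_a\|\le2\sqrt r/c$. Put $y_a=e^{ib_a}x_a$. It remains to show that $\|h\|\le r/2$.

Suppose not. Let $H,\Omega$ be the Taylor coefficients of $f_s$ at $h$. Let $\Omega^{(a)}$ be the quadratic Taylor coefficient of $f_{\sqrt r}$ at $b_a$. By Lemma 5,
$$\|H\|_1\le1,\qquad\tau(Hh)\ge\|h\|-r/8\ge\tfrac34\|h\|.\tag{11}$$

Vary $y$ as in Section 2. Apply Lemma 6 to $e^{i\eta(t)}e^{ih}$ and to each $e^{it\xi_a}e^{ib_a}$. This produces a competitor whose value of $\Phi$ is at most
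$$f_s(h+\eta(t))+c\sqrt r\sum_af_{\sqrt r}(b_a+t\xi_a).$$
So this smooth function of $t$ has a local minimum at $0$.

Its first derivative vanishes, so $|\tau(H\Sigma v)|\le c\sqrt r\sum_a\|\xi_a\|$. By (3) and duality,
$$\|u_aHu_a^*-\chi H\|_1\le c\sqrt r.\tag{12}$$
Its second derivative is nonnegative, so
$$\tau(HQ(v))+\langle\Omega\Sigma v,\Sigma v\rangle+c\sqrt r\sum_a\langle\Omega^{(a)}\xi_a,\xi_a\rangle\ge0.$$
By Lemma 5, $\operatorname{tr}\Omega\le4\beta^2/r$ and $c\sqrt r\operatorname{tr}\Omega^{(a)}\le c\beta$. The map $\xi_a\mapsto v_{j(a)}$ is an orthogonal transformation of $\mathcal H$. So conditions (b) and (c) of Proposition 2 hold with $q=1$, $R=4\beta^2$ and $\kappa=c\beta$.

Condition (a) holds too. If $\chi=1$, then $\tau(h)=0$, and (11) gives $\|H-\tau(H)\|_1\ge\frac34$. If $\chi=-1$, then (11) gives $\|H\|_1\ge\frac34$ and (12) gives $|\tau(H)|\le c/2$.

For a sufficiently small absolute $c$, this contradicts Proposition 2. ∎

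If $\|h\|\le1$ in Theorem A, iterate Lemma 7 and sum the geometric series. If $\|h\|>1$, take any solution of $w(y)=W$, which exists by part 1, and use $\|y_a-x_a\|\le2$. This proves Theorem A(2). ∎

## 7. Consequences

**Proof of Theorem B.** By Lemma 3, $w(x)W^*=e^{ih}$ for a balanced $h$ with $\|h\|_2\le\pi\|w(x)-W\|_2^{1/2}$. In the non-orientable case, $\|h\|_2\le\frac\pi2\|w(x)-W\|_2$. Apply Theorem A(1).

Taking $W=1$ gives HS-stability for $k\ge3$. The remaining closed surface groups are virtually abelian, and are covered by [HS]. ∎

**Proof of Theorem C.** For the first assertion, apply Theorem A(2) with $W=1$ and $h=\arg w(x)$, noting that $\|h\|\le\frac\pi2\delta$.

For the second, we may assume that $w$ is orientable and $\delta>0$. We cancel the winding number as Lubotzky and Salomon [LS] do for the torus. We have $|\nu(x)|\le n\delta/4$. Put $d=\lceil3\delta^{-1/2}\rceil\le4\delta^{-1/2}$.

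The clock and shift matrices, together with identity matrices, give tuples in $U(d)^k$ on which $w$ equals $e^{\pm2\pi i/d}$. Their winding numbers are $\pm1$. Add $|\nu(x)|$ copies of the appropriate tuple to $x$ as direct summands. The result has winding number zero, dimension at most $(1+\sqrt\delta)n$, and defect $O(\sqrt\delta)$. Apply Theorem A(2) to it. ∎

**Proof of Corollary D.** (1) Given a representation of $\Gamma_w$ in a matrix ultraproduct, lift the generators to unitary matrices. Their HS defect tends to zero along the ultrafilter. Theorem B replaces them by genuine representations without changing the limit trace.

For orientable surfaces of genus at least two, irreducible representations are dense in $\operatorname{Hom}(\Gamma_w,U(n))$. This is classical: they correspond to the stable bundles, which are dense in the moduli space of semistable bundles of rank $n$ and degree zero [NS, Se]. Their normalized characters are extreme traces.

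The amenable traces, in the sense of [BO, Chapter 6], form a closed face. This face contains the finite-dimensional traces and consists of hyperlinear traces. By the first paragraph it equals the set of hyperlinear traces, and by the second its extreme points are dense.

(2) Let $\pi:\Gamma\to U(M)$ be a homomorphism. Fang, Shi and Wen [FSW] proved that the self-adjoint pairs $(A_1,A_2)$ with $\{A_1,A_2\}'\cap M=\mathbb C$ are norm dense. So we can approximate $\pi(x_{k-1})$ and $\pi(x_k)$ by $e^{iA_1}$ and $e^{iA_2}$, for such a pair with $\|A_1\|,\|A_2\|<\pi$. These two unitaries have trivial relative commutant.

Keep them and $\pi|_\Lambda$ fixed. The remaining letters form a surface word in $k-2\ge3$ letters. Theorem B restores the relation by a small change in those letters alone. The resulting representation has trivial relative commutant, so it generates a factor and its trace is extreme.

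Every trace on $\Gamma$ comes from a representation in a separable II$_1$ factor, for example the free product of its GNS algebra with $L(\mathbb F_2)$. Hence the extreme traces are dense. The simplex is nontrivial because $\Gamma$ surjects onto $\mathbb Z$.

(3) Given an approximate representation, first correct its restriction to $\Lambda$ to a representation $\pi$. Then apply Theorem B with $W=\pi(\lambda)$. If $\lambda\in[\Lambda,\Lambda]$, then $\det W=1$. ∎

### Sharpness

*The exponent $1/2$ in Theorem A is optimal*, even for $W=1$ and $n=2$. Take $w$ orientable, $x_1=e^{ita}$ and $x_2=e^{itb}$ with $a,b$ noncommuting Hermitian matrices, and all other entries equal to $1$. The defect is $O(t^2)$. Every tuple $y$ within $\varepsilon t$ of $x$ satisfies
$$w(y)=1-t^2(ab-ba)+O(\varepsilon t^2+t^3),$$
which differs from $1$ for small $\varepsilon$ and $t$.

*Theorem A(1) fails for a single commutator.* Let $p\in M_n$ be a rank-one projection and $W=e^{-i\pi/n}(1-2p)$. Then $\det W=1$ and $\|W-1\|_2\to0$.

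If $[a,b]=W$, then a conjugate of $e^{i\pi/n}b$ is a rank-one perturbation of $b$. By interlacing, the numbers of eigenvalues of $b$ in any two half-open arcs of length $\pi/n$ differ by at most one. The average number is $1/2$, so each such arc contains at most one eigenvalue. Hence $\|b-1\|_2$ stays bounded below, and the approximate solution $(1,1)$ has no exact solution nearby.
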